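# Long-lived quantum vortex knots and links of every type in a harmonically trapped Bose–Einstein condensate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional Gross–Pitaevskii equation has long-lived vortex knots and links of every topological type, in an axisymmetric harmonic trap of any anisotropy. Given a link and a number $T$, for all sufficiently small healing lengths $\xi$ there is an open set of initial states whose vorticity stays on a rotating copy of that link for a time $T/\ln(1/\xi)$. The number of revolutions is proportional to $T$ and can therefore be made arbitrarily large. The proof includes a rigorous derivation of the filament equations proposed by Ruban. Long lifetimes in such traps were previously supported by simulations of torus knots and links.

## Introduction

A vortex knot in a one-component superfluid has no topological protection, because its strands can reconnect. In extensive simulations of uniform condensates, all the knots examined came untied [1]. A trap changes the problem. In the units of Ref. [3], a condensate in an axisymmetric harmonic trap obeys

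$$i\psi_t=-\tfrac12\Delta\psi+\xi^{-2}(|\psi|^2-\rho)\psi,\qquad \rho=\tfrac12(3-r^2-az^2),\tag{1}$$

where $a>0$ is the anisotropy and $\xi\ll1$ is the healing length. A coaxial vortex ring is in equilibrium at the maximum of $r\rho$, that is, at $r=1$, $z=0$. Put

$$\Lambda=\ln(1/\xi),\qquad h=\Lambda^{-1/2},\qquad \tau=\Lambda t,\qquad x=z+i(r-1).$$

We identify $\mathbb C$ with $\mathbb R^2$ and write a dot for the Euclidean product. Ruban [2] argued that $P$ vortex strands $x=hW_n(\varphi,\tau)$ near this ring move according to

$$2i\,\partial_\tau W_n=g_n\equiv-W_n''+\nabla_nU(W),\qquad U=-\tfrac12\sum_nW_n\cdot AW_n-\sum_{n\ne j}\ln|W_n-W_j|.\tag{2}$$

Here $A=\mathrm{diag}(a,3)$, primes denote $\partial_\varphi$, and the strands are permuted when $\varphi$ increases by $2\pi$. The Hamiltonian

$$H(W)=\int_0^{2\pi}\Big(\tfrac12\sum_n|W_n'|^2+U(W)\Big)d\varphi$$

is conserved. We call a solution *regular* if it is smooth and its strands never meet. It is then a closed braid of constant link type.

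Ruban tested this picture by simulating Eq. (1) at $\Lambda\approx3$ [3]. Two-strand torus knots and links survived for about a hundred revolutions. He asked whether other knots, such as the figure-eight and granny knots, can also be long-lived. Later simulations reached many hundreds of revolutions for torus structures near $\sqrt a\approx1.5$–$1.6$ [4], and helical solutions of a related filament model were analyzed in Ref. [5].

The closest rigorous results concern a uniform background. Jerrard and Smets [6], building on Contreras and Jerrard [7], derived the Klein–Majda–Damodaran system for nearly parallel filaments in a cylinder. Del Pino, Juneman, Musso and Wei [8] constructed solutions following any smooth embedded binormal flow. We know of no proved lifetime bound of the present kind in a harmonic trap.

Our purpose is to prove that, **for every link type and every $a>0$, the attainable value of $\Lambda T_{\rm life}$ tends to infinity as $\xi\to0$.** Theorem 1 derives Eq. (2) from Eq. (1) on any finite interval of $\tau$. Theorem 2 realizes every link by a rotating solution of Eq. (2) on an arbitrarily long interval.

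The modulated energy and the test functions used for Theorem 1 follow the scheme of Ref. [6]. The new difficulties are that the density vanishes at the edge of the cloud and that the ring sits at a *maximum* of the vortex energy. Theorem 2 adapts petal projections of knots [9] and arc presentations [10].

## Analytical method

Below, $C$ and $c$ are positive constants that may depend on $a$, $W$ and $T$. The symbol $o(1)$ refers to $\xi\to0$ with all other parameters fixed. We often use the fact that an asymptotic inequality holds uniformly if every sequence has a subsequence along which it holds. The function $\chi$ is a radial cutoff, equal to $1$ on the unit disc and to $0$ outside the disc of radius $2$.

### Variables

Equation (1) is globally well posed in $\Sigma=\{\psi\in H^1:\ |\mathbf r|\psi\in L^2\}$ [11]. Let $\eta>0$ be the axisymmetric minimizer of its energy. Then $\eta^2\le3/2$ and

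$$\|\eta^2-\rho_+\|_{L^1(\mathbb R^3)}\to0,\qquad \eta^2=\rho+O(\xi^2),\quad\nabla\eta^2=\nabla\rho+O(\xi)\quad\text{locally in }\{\rho>0\}.\tag{3}$$

The first of these standard facts follows by comparing energies with a smoothed $\sqrt{\rho_+}$. For the others, small multiples of the first Dirichlet eigenfunction of a ball are subsolutions, so $\eta\ge c$ locally. The difference $w=\eta-\sqrt\rho$ satisfies $-\xi^2\Delta w+2\eta(\eta+\sqrt\rho)w=\xi^2\Delta\sqrt\rho$. The maximum principle gives $w=O(\xi^2)$. Hence $\Delta w=O(1)$ and $\nabla w=O(\xi)$.

Put $u=\psi/\eta$, $m=r\eta^2$ and $m_0=r\rho=1-\frac12x\cdot Ax+O(|x|^3)$. From now on $\nabla$ acts in the meridional plane, and $\nabla^\perp=(\partial_2,-\partial_1)=-i\nabla$. Equation (1) becomes

$$iu_t=\mathcal N\equiv-\frac{\operatorname{div}(m\nabla u)}{2m}-\frac{u_{\varphi\varphi}}{2r^2}+\frac{\eta^2}{\xi^2}(|u|^2-1)u.\tag{4}$$

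The conserved energy, counted from that of $\eta$, is [12]

$$\mathcal E=\int_0^{2\pi}E\,d\varphi+K,\qquad E(\varphi)=\int\frac m2|\nabla u|^2dx+\Pi(\varphi),$$

$$\Pi=\int\frac{m\eta^2}{2\xi^2}(1-|u|^2)^2dx,\qquad K=\iint\frac{m}{2r^2}|u_\varphi|^2dx\,d\varphi .$$

We locate vortices through the current $j=\operatorname{Im}(u^*\nabla u)$ and the vorticity $J=\frac12\operatorname{curl}j$. A unit vortex contributes $\pi$ to $\int J$. When we use the stretched coordinate $y=x/h$, derivatives, $j$ and $J$ are taken with respect to $y$.

Fix a regular solution $W$ on $[0,T]$. Choose $\kappa<1$ so that its strands stay more than $10\kappa$ apart, and choose $R_0>\max|W_n|+5$. Define

$$d(\varphi)=\sup_\zeta\Big|\int\zeta J\,dy-\pi\sum_n\zeta(W_n)\Big|,\qquad \mathcal D=\int_0^{2\pi}d(\varphi)\,d\varphi,$$

where $\zeta$ ranges over $1$-Lipschitz functions vanishing for $|y|\ge R_0$. Thus $\mathcal D$ measures, on the scale of the knot, the distance between the actual vortices and the braid $W$. It is continuous in $\psi\in\Sigma$.

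### Known estimates

Let $G_\varepsilon(u)=\int[\frac12|\nabla u|^2+(1-|u|^2)^2/2\varepsilon^2]$. We use three published facts about families with $G_\varepsilon\le C|\ln\varepsilon|$ on a smooth bounded domain.

**(A)** [13, Theorems 4.1 and 6.1] In two dimensions, for each $\theta<1$ there is $\beta>0$ with the following property for small $\varepsilon$. There are points $b_i$ and integers $d_i$ with $\theta\pi|\ln\varepsilon|\sum|d_i|\le G_\varepsilon$ and
$$\Big|\int\zeta J-\pi\sum d_i\zeta(b_i)\Big|\le\varepsilon^\beta\|\nabla\zeta\|_\infty$$
for all Lipschitz $\zeta$ vanishing on the boundary.

**(B)** [14] If $J\to\pi\sum d_i\delta_{b_i}$ in this dual norm on a disc, then $G_\varepsilon-\pi|\ln\varepsilon|\sum|d_i|$ is bounded below. If the limit is one unit vortex at the centre and the radius is $R$, then $G_\varepsilon\ge\pi\ln(R/\varepsilon)+\gamma-o(1)$. The core constant $\gamma$ is the limit of $\min G_1-\pi\ln R$ over discs of radius $R\to\infty$ with boundary value $x/|x|$.

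**(C)** [15] In three dimensions, along a subsequence, the forms $\operatorname{Im}(\partial_ku^*\partial_lu)$ converge as distributions to a closed measure-valued form $\mathcal J$. The tensors $\partial_ku\cdot\partial_lu/|\ln\varepsilon|$ converge to a measure $\mu$. For continuous compactly supported vector fields $X,Y$,
$$\Big|\int\mathcal J(X,Y)\Big|^2\le\int\mu(X,X)\int\mu(Y,Y).$$
By localization, the densities satisfy the same inequality almost everywhere.

### Energy of the distant flow

Let $\mathcal O=\{r>0,\ \rho>0\}$. Consider phases $\theta=\arg x+w$, where $w\in C_c^\infty(\mathbb R^2)$ is constant near $0$. Consider also stream functions $\Phi$ that are smooth in $\mathcal O\setminus\{0\}$, vanish near $\partial\mathcal O$, and equal $-\ln|x|+c_\Phi$ near $0$. With integrals over $\mathcal O\cap\{|x|>\ell\}$, put

$$\Gamma_+(\theta)=\lim_{\ell\to0}\Big[\int\frac{m_0}2|\nabla\theta|^2+\pi\ln\ell\Big],\qquad \Gamma_-(\Phi)=\lim_{\ell\to0}\Big[2\pi\Phi|_{|x|=\ell}-\int\frac{|\nabla\Phi|^2}{2m_0}+\pi\ln\ell\Big].$$

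Integration by parts gives $\Gamma_+-\Gamma_-=\frac12\int_{\mathcal O}m_0|\nabla\theta-\nabla^\perp\Phi/m_0|^2$.

This difference can be made arbitrarily small. A field in $L^2(m_0)$ orthogonal to all $\nabla^\perp\zeta/m_0$, $\zeta\in C_c^\infty(\mathcal O)$, is a gradient $\nabla w$. Since $m_0$ is log-concave, it decreases along rays from $0$. Therefore the gradients of $w(\lambda x)$, $\lambda\uparrow1$, converge to $\nabla w$ in $L^2(m_0)$, and these functions can be mollified. Making a smooth function constant near $0$ changes its gradient arbitrarily little in $L^2$.

Hence $\Gamma=\inf\Gamma_+=\sup\Gamma_-$ is well defined. Set

$$E_*=\pi P\Lambda+\pi P(P-1)\ln(1/h),\qquad c_*=P\gamma+P^2\Gamma,\qquad c_\xi=2\pi(E_*+c_*).$$

### One meridional plane

Call the plane at angle $\varphi$ *ordinary* if $E(\varphi)\le\pi(P+\frac12)\Lambda$. Fix a disc $B_*=\{|x|<\delta_0\}$ on which $m$ and $\eta$ are so close to $1$ that (A) gives $\sum|d_i|\le P$ on ordinary planes.

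Suppose $0\le\zeta\le1$ and $\sum d_i\zeta(b_i)>P-1$. Then the plane contains in $B_*$ exactly $P$ positive vortices, counted with multiplicity, and all lie in the support of $\zeta$. For distinct points $F_n$, write $v_F(y)=\sum_ni(y-F_n)/|y-F_n|^2$.

**Lemma 1.** *Consider ordinary planes with $P$ positive vortices $b_n$.*

*(a) If $|b_n|\le2s$ and $h\le s\le\delta_0/3$, then $E\ge E_*+\frac12\Pi-C(1+\Lambda s^2)$.*

*(b) Suppose $b_n/h\to F_n$, with distinct limits. For any bounded region $\Omega$ at positive distance from the $F_n$,*
$$E\ge E_*+c_*+\pi U(F)+\tfrac14\int_\Omega|\nabla u-iv_Fu|^2dy-o(1).$$

*Proof.* Let $\Psi$ be supported in a fixed compact subset of $\mathcal O$, with $|\nabla\Psi|=O(1/h)$. Suppose it takes its maximum $\Psi_{\max}$ on a set $\mathcal C$ containing the $b_n$, and put $v=\nabla^\perp\Psi/m$. We have
$$|\nabla u|^2=|\nabla u-ivu|^2+2v\cdot j-|v|^2|u|^2 .$$
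On the support, $|u|^2-1=O(\xi\sqrt\Lambda)$ in $L^2$. Therefore

$$\int_{\mathcal C^c}\frac m2|\nabla u|^2=\int_{\mathcal C^c}\frac m2|\nabla u-ivu|^2+2\int\Psi J-\int\frac{|\nabla\Psi|^2}{2m}+o(1).\tag{5}$$

(a) Take $\Psi=P\ln(\delta_0/\max(|x|,3s))$ in $B_*$ and zero outside. By (A), $2\int\Psi J=2\pi P\Psi_{\max}+o(1)$. So (5) bounds the gradient energy in $|x|>3s$ below by $\pi P^2\ln(1/s)-C$.

In $|x|<3s$ we have $m\ge1-Cs^2$. Apply (B) after rescaling, with $\varepsilon=2\xi/s$, which uses at most half of the potential energy. The contribution is at least $(1-Cs^2)(\pi P\ln(s/\xi)-C)$. Add the two bounds and use $\ln(s/h)\le\Lambda s^2$.

(b) Take $\ell=\sqrt h$, a large constant $N$, and

$$\Psi=\min\Big\{P\Phi-\chi(x/\ell)\sum_n\ln\Big|1-\frac{hF_n}x\Big|,\ \Psi_{\max}\Big\},\qquad\Psi_{\max}=N+P\ln\frac1h+Pc_\Phi .$$

Then $\mathcal C=\{\prod_n|y-F_n|\le e^{-N}\}$. This set contains discs about the $F_n$ with radii
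$$\kappa_n=(1-o_N(1))\,e^{-N}\prod_{j\ne n}|F_n-F_j|^{-1},$$
where $o_N(1)\to0$ as $N\to\infty$. On the $n$th disc, $m\ge1-(\frac12F_n\cdot AF_n+o_N(1))/\Lambda$. By (B), the discs carry energy at least

$$\pi P\ln(h/\xi)-\pi PN+P\gamma+\pi U(F)-o_N(1)-o(1).\tag{6}$$

Green's formula in $|x|<\ell$ and the definition of $\Gamma_-$ in $|x|>\ell$ give

$$\int\frac{|\nabla\Psi|^2}{2m}=\pi P\Big(\Psi_{\max}-P\ln\frac1\ell-Pc_\Phi\Big)+P^2\Big(\pi\ln\frac1\ell+2\pi c_\Phi-\Gamma_-\Big)+o(1).$$

Consequently

$$2\pi P\Psi_{\max}-\int\frac{|\nabla\Psi|^2}{2m}=\pi PN+\pi P^2\ln\frac1h+P^2\Gamma_-+o(1).\tag{7}$$

Split $\Psi$ by a fixed cutoff into a part supported in $B_*$ and a part supported away from $0$. By (A), the first contributes $2\pi P\Psi_{\max}+o(1)$ to $2\int\Psi J$. Again by (A), the second contributes at most $O(1/\Lambda)$ times the energy outside $\mathcal C$, plus $o(1)$.

Absorbing this last term multiplies the lower bound from (5) by $1-O(1/\Lambda)$. That is harmless, because (7) is $O(\ln\Lambda)$. On $\Omega$ we have $m\to1$ and $v\to v_F$ in the variable $y$. Add (6) and (7), and then let $N\to\infty$ and $\Gamma_-\to\Gamma$. ∎

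### Comparison of different planes

**Lemma 2.** *Let $\mathcal E=O(\Lambda)$, $s\ge h$ and $K=O(\Lambda s^2)$. Let $\zeta$ be a fixed smooth function with $\zeta(x/s)$ supported in $B_*$. For ordinary planes $\varphi_1<\varphi_2$, which may depend on $\xi$,*

$$\limsup\Big|\int\zeta(x/s)[J(\varphi_2)-J(\varphi_1)]dx\Big|^2\le C\|\nabla\zeta\|_\infty^2\,\limsup\frac1\Lambda\int_{\varphi_1}^{\varphi_2}E\,d\varphi\ \limsup\frac K{\Lambda s^2}.$$

*Proof.* Continue $u$ independently of $\varphi$ beyond both ends of the interval. In the variables $(x/s,\varphi)$ the energy is $O(\Lambda)$, so (C) applies with $\varepsilon=\xi/s$.

Let $\omega(\varphi)$ be a cutoff equal to $1$ near the interval. Since the vorticity form is closed, the difference in question equals, up to sign, the integral of that form on the pair $(\omega\nabla^\perp\zeta,e_\varphi)$. Apply (C) and shrink the support of $\omega$ to the interval. The added pieces are negligible because the two end planes are ordinary. ∎

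The next lemma prevents the strands from gaining energy by sliding away from the maximum of $m_0$. Put
$$\Omega_R=\{(y,\varphi):\ |y|<2R,\ |y-W_n|>\kappa\text{ for all }n\},\qquad R\ge R_0.$$

**Lemma 3.** *There is $\delta_1>0$ with the following property. Suppose $\xi\to0$, $\mathcal D\le\delta_1$ and $\mathcal E\le c_\xi+\pi H(W)+1$, at times converging in $[0,T]$. Then, along a subsequence:*

1. *$K+\int\Pi\,d\varphi\le C$. The non-ordinary planes carry total energy at most $C$ and have measure $O(1/\Lambda)$.*

2. *On ordinary planes the points $b_n/h$ converge uniformly to a braid $F\in H^1$ with $|F_n-W_n|<\kappa/2$. Also $J\to\pi\sum\delta_{F_n}$ in the $\varphi$-integrated dual Lipschitz norm on every bounded $y$-region.*

3. *In the variables $(y,\varphi)$, with $\nu=\sum_n\delta_{F_n(\varphi)}d\varphi$, the form $\mathcal J$ is $\pi$ times the current along $F$. For $k,l\in\{1,2\}$,*
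$$\mu_{kl}=\pi\delta_{kl}\nu,\qquad\mu_{k\varphi}=-\pi F'_k\,\nu .$$

4. *With $Z=\nabla u-iv_Fu$ and $c$ independent of $R$,*
$$\mathcal E-c_\xi\ge\pi H(F)+c\|Z\|^2_{L^2(\Omega_R)}-o(1).$$

*Proof.* Constants in this proof do not depend on the small number $\delta_1$.

(1) Call a plane *good* if it is ordinary and $d\le\sqrt{\delta_1}$. A good plane has one vortex within $C\sqrt{\delta_1}$ of each $W_n$. By Lemma 1(a), it has $E\ge E_*-C$.

The planes with $d>\sqrt{\delta_1}$ have measure at most $\sqrt{\delta_1}$. The energy bound then shows that the non-good planes have measure at most $C\sqrt{\delta_1}$. It also shows that their total energy, and $K$, are at most $C\sqrt{\delta_1}\Lambda$. Thus every ordinary plane is joined to a good one by an interval on which $\int E\le C\sqrt{\delta_1}\Lambda$.

Choose
$$s^2=(R_0^2+\delta_1^{1/4}K)/\Lambda ,$$
which is small. By Lemma 2, $\int\chi(x/s)J\,dx$ differs from $\pi P$ by at most $C\delta_1^{1/8}$ on every ordinary plane. So every such plane has $P$ positive vortices in $|x|\le2s$. Lemma 1(a) gives
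$$E\ge E_*+\tfrac12\Pi-C-C\delta_1^{1/4}K .$$

On non-ordinary planes, $E-E_*\ge cE\ge c\Pi$. Integrating over $\varphi$ yields $K\le C+C\delta_1^{1/4}K$, so $K\le C$. The other claims in (1) follow from the same two inequalities.

(2) Now all the $b_n/h$ are bounded, and $\int_IE\le C\Lambda|I|+C$ for every interval $I$. Lemma 2 with $s=h$ shows that the configurations on two ordinary planes differ by at most $C|\varphi_1-\varphi_2|^{1/2}+o(1)$. Comparison with a nearby good plane puts one vortex within $C\delta_1^{1/4}$ of each $W_n$. The Arzelà–Ascoli argument gives a continuous limit $F$.

On any plane, the identity $\int\zeta J=\frac12\int\nabla^\perp\zeta\cdot j$ bounds the dual norm of $J$ on a bounded $y$-region by a constant times $\sqrt E+\xi E/h$. By (1), its integral over the non-ordinary planes tends to zero. That $F\in H^1$ is shown in the next step.

(3) The bound on $K$ allows us to apply (C) in $(y,\varphi)$, and $\mathcal J_{12}=\pi\nu$. For every orthonormal meridional frame, the densities with respect to $\nu$ satisfy $\mu_{11}\mu_{22}\ge\pi^2$. The energy bound limits the total mass of $\mu_{11}+\mu_{22}$ to that of $2\pi\nu$. Hence $\mu_{kl}=\pi\delta_{kl}\nu$.

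By (C), $\mathcal J_{k\varphi}$ has a square-integrable density with respect to $\nu$. Test $d\mathcal J=0$ near one strand with functions linear in $y$. This gives $F\in H^1$, $\mathcal J_{1\varphi}=-\pi F_2'\nu$ and $\mathcal J_{2\varphi}=\pi F_1'\nu$.

Next apply (C) to $e_1$ and $e_2+\lambda e_\varphi$:
$$(\pi-\lambda\pi F_2')^2\le\pi(\pi+2\lambda\mu_{2\varphi}+\lambda^2\mu_{\varphi\varphi}).$$
Equality holds at $\lambda=0$, so $\mu_{2\varphi}=-\pi F_2'$. The other component is obtained in the same way.

(4) Positivity of $\mu$ gives $\mu_{\varphi\varphi}\ge\pi|F'|^2\nu$. Hence $K\ge\frac\pi2\int\sum|F_n'|^2-o(1)$. By (2), Lemma 1(b) holds uniformly on ordinary planes, with a smaller coefficient in place of $\frac14$. On the other planes, $E-E_*\ge cE$ controls $\int|Z|^2$. Integrate over $\varphi$. ∎

### Preparation of the initial state

**Lemma 4.** *There are initial states in $\Sigma$ with $\mathcal D\to0$ and $\mathcal E\le c_\xi+\pi H(W)+o(1)$.*

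*Proof.* Let $V$ be a minimizer in the definition of $\gamma$ on a large disc of radius $R$, extended by $x/|x|$. With $\ell=\sqrt h$, put

$$u=\exp\Big\{iPw-i\big(1-\chi(x/\ell)\big)\sum_n\arg\Big(1-\frac{hW_n}x\Big)\Big\}\prod_nV\Big(\frac{x-hW_n}\xi\Big).$$

For $|x|>2\ell$ this equals $e^{iP\theta}$ and does not depend on $\varphi$, so $\eta u\in\Sigma$. The vorticity lies in the cores $|x-hW_n|\le R\xi$, so $\mathcal D\to0$. Up to $o(1)$, the energy $E$ is the sum of four terms:

- The cores give $P(\pi\ln R+\gamma+o_R(1))$.
- The rest of $|x|<\ell$, with $m$ replaced by $1$, gives $-\pi P\ln(R\xi)-\pi\sum_{n\ne j}\ln|hW_n-hW_j|+\pi P^2\ln\ell$.
- The correction $m-1$ in that region gives $-\frac\pi2\sum W_n\cdot AW_n$.
- By (3), the region $|x|>\ell$ gives $P^2(\Gamma_+-\pi\ln\ell)$.

Near the $n$th strand, $u_\varphi=-hW_n'\cdot\nabla_xu$ to leading order. Thus $K\to\frac\pi2\int\sum|W_n'|^2$. Finally let $R\to\infty$ and $\Gamma_+\to\Gamma$ along a diagonal sequence. ∎

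## Results

### The filament equations hold in the trap

**Theorem 1.** *Let $W$ be a regular solution of (2) on $[0,T]$, and let $\delta>0$. There are $\delta'>0$ and $\xi_0>0$ such that, for $\xi<\xi_0$, every solution of (1) with*

$$\mathcal D(0)<\delta',\qquad\mathcal E<c_\xi+\pi H(W)+\delta'\tag{8}$$

*satisfies $\mathcal D<\delta$ for $0\le t\le T/\Lambda$. The initial states satisfying (8) form a nonempty open subset of $\Sigma$.*

No symmetry is imposed on the initial state, and $\delta'$ does not depend on $\xi$. Lemma 3 describes the conclusion in more detail. As $\delta',\xi\to0$, the three-dimensional vorticity near the ring converges to that of the closed braid $W(\tau)$. Outside a set of angles of measure $O(1/\Lambda)$, each meridional plane has exactly $P$ unit vortices in $B_*$, within $o(h)$ of the points $hW_n$.

*Proof.* Openness is clear, and Lemma 4 gives nonemptiness. It suffices to treat sequences with $\xi,\delta'\to0$. We work up to the first time $\tau_\xi\le T$ at which $\mathcal D$ reaches $\delta_1$, so that Lemma 3 applies. Write $f=F-W$, with $\|f\|$ its $L^2$ norm, and $\|Z\|=\|Z\|_{L^2(\Omega_R)}$.

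*Step 1: modulated energy.* Define

$$\Theta=\sum_n\chi\Big(\frac{y-W_n}{2\kappa}\Big)\big[g_n\cdot(y-W_n)-\lambda|y-W_n|^2\big],\qquad \mathcal M=\mathcal E-c_\xi-\pi H(W)-\iint\Theta J\,dy\,d\varphi .$$

Since $g$ is the gradient of $H$, Taylor's formula gives $H(F)-H(W)-\int g\cdot f\ge-C\|f\|^2$. Fix $\lambda$ larger than this constant. Lemma 3 then gives

$$\mathcal M\ge c(\|f\|^2+\|Z\|^2)-o(1),\qquad\mathcal D^2\le C\mathcal M+o(1).\tag{9}$$

Initially $\mathcal M\le o(1)$. Only the last term of $\mathcal M$ depends on time.

*Step 2: evolution of the vorticity.* Equation (4) implies $\partial_tJ=\operatorname{curl}(\mathcal N\cdot\nabla u)$. Put $X=\nabla^\perp\Theta$, which is divergence-free, and integrate by parts. In the variables $(y,\varphi,\tau)$, with summation over $k,l$,

$$\begin{aligned}\frac d{d\tau}\iint\Theta J={}&\iint\Theta_\tau J+\frac12\iint\big(\partial_lX_k-X_k\,\partial_l\ln m\big)\,\partial_lu\cdot\partial_ku\\&+\frac1{2\Lambda}\iint r^{-2}\,\partial_\varphi X_k\;u_\varphi\cdot\partial_ku+O\Big(hK+h\int\Pi\,d\varphi\Big).\end{aligned}\tag{10}$$

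The remainder comes from the gradients of $r^{-2}$ and $\eta^2$, and it is $o(1)$. The time-integrated identity extends from smooth solutions to solutions in $\Sigma$ by continuous dependence on the data.

By (3), $\nabla_y\ln m=-(Ay+o(1))/\Lambda$. By Lemma 3(3), the terms containing $\ln m$ and $\partial_\varphi X$ converge to

$$\frac\pi2\int\sum_n\big[X(F_n)\cdot AF_n-X_\varphi(F_n)\cdot F_n'\big]d\varphi .$$

The symmetric part of $\nabla X$ vanishes within $2\kappa$ of the strands, so it is supported in $\Omega_R$. There, with $v=v_F$,

$$\partial_lu\cdot\partial_ku=v_lv_k+v_l(j-v)_k+(j-v)_lv_k+Z_l\cdot Z_k-v_lv_k(|u|^2-1),$$

and $j-v=(iu)\cdot Z+v(|u|^2-1)$.

The tensor $v_lv_k-\frac12|v|^2\delta_{lk}$ is divergence-free away from the $F_n$. Integration by parts outside small discs gives

$$\frac12\int\partial_lX_k\,v_lv_k\,dy=\pi\sum_{n\ne j}X(F_n)\cdot\frac{F_n-F_j}{|F_n-F_j|^2}.$$

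Let $S=(\operatorname{sym}\nabla X)v_W$, a smooth compactly supported field. Replacing $v_F$ by $v_W$ in the coefficient of $j-v_F$ costs $O(\|f\|\,\|Z\|)+o(1)$. Thus (10) equals

$$\pi Q+\iint S\cdot(j-v_F)+O(\|f\|^2+\|Z\|^2)+o(1),\tag{11}$$

where
$$Q=\int\sum_n\Big[\Theta_\tau-\tfrac12X\cdot\nabla_nU(F)-\tfrac12X_\varphi\cdot F_n'\Big]_{y=F_n}d\varphi .$$

*Step 3: $Q$ is quadratic in $f$.* Suppress the strand index. At $y=F$,

$$\Theta_\tau=g_\tau\cdot f+2\lambda f\cdot W_\tau,\qquad X=-i(g-2\lambda f),\qquad X_\varphi=-i(g'+2\lambda W').$$

Here we used $g\cdot W_\tau=0$. Substitute $ig=-2W_\tau$ and $g_\tau=-W_\tau''+\nabla^2U(W)W_\tau$, and integrate by parts in $\varphi$. The linear terms cancel, leaving

$$Q=\lambda\int(if)\cdot[\nabla U(W)-\nabla U(F)]-\int W_\tau\cdot[\nabla U(F)-\nabla U(W)-\nabla^2U(W)f]=O(\|f\|^2).$$

*Step 4: the remaining term averages out.* Write $S=\nabla p+\nabla^\perp q$, where $p,q=O(|y|^{-1})$ and their gradients are $O(|y|^{-2})$. Put $p_R=\chi(y/R)p$ and $q_R=\chi(y/R)q$.

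The field $S-\nabla p_R-\nabla^\perp q_R$ is supported in $R\le|y|\le2R$ and has $L^2$ norm $O(1/R)$. Since $\|Z\|\le C$ independently of $R$, it contributes at most $C/R+o(1)$. Moreover,

$$\iint\nabla^\perp q_R\cdot(j-v_F)=2\iint q_RJ-2\pi\int\sum_nq_R(F_n)\to0,\qquad\int\nabla p_R\cdot v_F\,dy=0 .$$

What remains is $I=\iint m\nabla p_R\cdot j$, up to $o(1)$, because $m-1=O(1/\Lambda)$ while $j=O(\sqrt\Lambda)$ in $L^1$. The continuity equation of (4) gives

$$I=\frac d{d\tau}\iint m(|u|^2-1)p_R-\iint m(|u|^2-1)\partial_\tau p_R-h^2\iint\frac m{r^2}\operatorname{Im}(u^*u_\varphi)\,\partial_\varphi p_R .$$

Here $|u|^2-1\to0$ in $L^2$, and the last term is $O(h)$ because $K\le C$. So $\int_0^\tau I\to0$ uniformly in $\tau\le\tau_\xi$.

*Step 5: conclusion.* Combining these estimates with (9), we obtain, uniformly for $\tau\le\tau_\xi$,

$$\Big|\frac{d\mathcal M}{d\tau}+I\Big|\le C\mathcal M+\frac CR+o(1).$$

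Gronwall's inequality gives $\sup\mathcal M\le C/R+o(1)$, with $C$ independent of $R$. Since $R$ is arbitrary, (9) gives $\sup\mathcal D\to0$. By continuity $\mathcal D$ never reaches $\delta_1$, so $\tau_\xi=T$. ∎

For $a=3$, Eq. (2) has the torus solutions of Ref. [2],

$$W_n=Be^{i(Q\varphi+2\pi n)/P-i\Omega\tau},\qquad\Omega=\frac12\Big(\frac{Q^2}{P^2}-3\Big)-\frac{P-1}{2B^2},$$

for all integers $P\ge1$ and $Q$. They are regular for all $\tau$. Theorem 1 therefore proves $\Lambda T_{\rm life}\to\infty$ at $a=3$ for the two-strand trefoil, Hopf link and folded unknot simulated in Ref. [3].

### Every knot and link is long-lived

**Theorem 2.** *For every $a>0$, every tame link type $L$ and every $T>0$, Eq. (2) has a regular solution on $[0,T]$ whose closure is $L$. Up to a small deformation, it rotates about the equilibrium ring with period $4\pi/\sqrt{3a}$ in $\tau$.*

*Consequently, for every $\delta>0$ and all sufficiently small $\xi$, there is a nonempty open set of initial states of (1) whose vortices follow this link, with $\mathcal D<\delta$, for $0\le t\le T/\Lambda$.*

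*Proof.* We spread the link over many turns around the axis. With $M$ turns per component, the strands will be at least $c/M$ apart, while Kelvin-wave dispersion moves them by only $O(M^{-2})$.

*Step 1: a presentation by petals.* Choose disjoint intervals $[\vartheta_l-\vartheta_0,\vartheta_l+\vartheta_0]\subset(-\pi/4,\pi/4)$, one for each component, with $\vartheta_1>\vartheta_2>\cdots$. Put $\vartheta_l(\sigma)=\vartheta_l+\vartheta_0\cos\sigma$ and

$$Y_l(\sigma)=\pm\sin(N_l\sigma)\,e^{i\vartheta_l(\sigma)},\qquad\sigma\in\mathbb R/2\pi\mathbb Z .$$

These planar curves are immersed. The only two parameters with a given value of $\vartheta_l(\sigma)$ are $\pm\sigma$, and they give opposite points. So each open ray from $0$ meets the union of the curves at most once.

We claim that one can choose the integers $N_l$, the signs, and distinct angles $\theta_{lk}$ with the following property. Any smooth curves $(Y_l(\sigma),\varphi_l(\sigma))$ in the solid torus that satisfy $\varphi_l(k\pi/N_l)\equiv\theta_{lk}\pmod{2\pi}$ form the link $L$.

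To prove this, draw a diagram of $L$ in a plane $(\mathsf x,\mathsf y)$, with a base point of each component on the axis $\mathsf x=0$. Order the points of the diagram first by component and then along the component from its base point. By a planar isotopy, move a crossing into $\mathsf x>0$ if its earlier branch passes over, and into $\mathsf x<0$ otherwise. Make the diagram transverse to the axis.

Let $N_l$ be the number of intersections of component $l$ with the axis. It is even. Add $N_l$ more intersections by a small zigzag just before the base point. Parametrize the component so that the intersections occur at $\sigma=k\pi/N_l$, with the base point at $\sigma=0$.

All crossings now have parameters in $(0,\pi)$, where $\vartheta_l(\sigma)$ decreases. Lift the diagram with height $\mathsf z=\mathsf x\tan\vartheta_l(\sigma)$. Every crossing has the correct overpass, so the lifted curves form $L$.

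Pass stereographically to $S^3=\{|\zeta|^2+|w|^2=1\}$, with $\zeta$ a positive multiple of $\mathsf x+i\mathsf z$. The link takes the form

$$\zeta=\pm\sqrt{1-|w(\sigma)|^2}\;e^{i\vartheta_l(\sigma)},$$

with the sign pattern of $Y_l$. Let $\theta_{lk}=\arg w(k\pi/N_l)$.

The curves $\zeta=\frac12Y_l$, $\arg w=\varphi_l$ have the same form and the same values of $w$ at the zeros of $\zeta$. Interpolate linearly between the two functions $w_0$ and $w_1$. Then
$$1-|w_\lambda|^2=(1-\lambda)(1-|w_0|^2)+\lambda(1-|w_1|^2)+\lambda(1-\lambda)|w_0-w_1|^2$$
keeps its nondegenerate double zeros, so its signed square root is smooth.

Throughout the interpolation, each open page $\arg\zeta=\text{const}$ is met at most once, and the points on $\zeta=0$ stay fixed. Hence it is an isotopy. Identifying this solid torus with the physical one may reflect the link, in which case we start from the mirror image of $L$. This proves the claim.

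*Step 2: many turns.* Choose smooth periodic functions $\theta_l(\sigma)$ with $\theta_l(k\pi/N_l)=\theta_{lk}$. Let $M$ be a large multiple of all the $2N_l$, and put

$$\varphi=M\sigma+\theta_l(\sigma).$$

Each component becomes a function $Y(\varphi)$ of period $2\pi M$, that is, a cycle of $M$ strands. By Step 1, the resulting closed braid is $L$.

Different strands at the same angle are at least $c/M$ apart, with $c$ independent of $M$. Suppose not. Then there are pairs of parameters with congruent angles and $M|Y-\tilde Y|\to0$. Pass to a subsequence along which both parameters converge.

If the limits coincide, the lifted angles differ by a nonzero multiple of $2\pi$. Then $|\sigma-\tilde\sigma|\ge c/M$, which contradicts the immersion property.

Otherwise the limits are two different zeros. Let $\epsilon$ and $\tilde\epsilon$ be the offsets from these zeros. Since the $\theta_{lk}$ are distinct, congruence of the angles forces $|\epsilon-\tilde\epsilon|\ge c/M$.

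- If the two branches have different directions, then $|Y-\tilde Y|\ge c(|\epsilon|+|\tilde\epsilon|)$.
- If they have the same direction, the zeros are $\pm k\pi/N_l$ on one component. Then $|Y-\tilde Y|\ge|\sin N_l\epsilon-\sin N_l\tilde\epsilon|/\sqrt2$.

Both cases give a contradiction.

*Step 3: evolution.* First omit the interaction from (2), which leaves $w_\tau=\frac i2(w''+Aw)$. The real $2\times2$ matrix $\mathcal U(\tau)=\exp(iA\tau/2)$ is an elliptic rotation with period $4\pi/\sqrt{3a}$, because $(iA)^2=-3a$.

The function $\mathcal UY$ solves the linear equation up to the residual $\frac i2\mathcal UY''$. In the norm $H^1$ with respect to the variable $\varphi/M$, this residual is $O(M^{-2})$. In the same norm, the generator is skew-adjoint plus an operator bounded independently of $M$. Duhamel's formula therefore gives

$$\sup_{\varphi,\ \tau\le T}|w-\mathcal UY|\le C(T)M^{-2}.$$

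Fix $M$ so large that this is much smaller than the separation $c/M$ of the strands of $\mathcal UY$.

Now put $W=Bw_B$. The equation for $w_B$ is the linear one plus $B^{-2}$ times the interaction, which is smooth while the strands stay apart. For large $B$, Duhamel's formula and Gronwall's inequality give a smooth solution on $[0,T]$ within $M^{-2}$ of $w$. Hence

$$W=B\big[\,\mathcal U(\tau)Y+O(M^{-2})\,\big]$$

is regular, and its closure is $L$ throughout $[0,T]$. Theorem 1 gives the last assertion. ∎

## Conclusions

Every knot and link can be long-lived in a harmonically trapped condensate, at any anisotropy. This includes the figure-eight and granny knots asked about in Ref. [3]. The structures of Theorem 2 complete $\sqrt{3a}\,T/4\pi$ revolutions with $T$ arbitrary. They persist under all sufficiently small perturbations of the initial state, including sound and non-axisymmetric distortions.

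The result has three limitations.

- It is asymptotic and gives no explicit $\xi_0$, so it does not predict lifetimes at $\Lambda\approx3$.
- The knot is identified through its vorticity. Microscopic vortex loops that vanish in this description are not excluded.
- In Theorem 2 the number of strands grows with $T$, and the tolerance $\delta'$ depends on $T$. Stability for infinite time is not claimed.

A natural next problem is to find the growth rate of $\Lambda T_{\rm life}$ for a fixed braid.
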